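\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\per}{per}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem*{maintheo}{Main Theorem}
\newtheorem*{theoA}{Theorem A}
\newtheorem*{theoB}{Theorem B}
\newtheorem{ques}{Question}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}

\title{The generic convex drum can be heard}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We answer Kac's question for generic convex drums. In the space of convex plane domains with the Hausdorff metric, those that are determined among all convex domains by their Dirichlet spectrum form a dense $G_\delta$.
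\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Kac's problem, and its solution for generic convex domains}

The lowest tone of a string gives its length, and the two lowest tones of a rectangular membrane give its sides. When a shape depends on finitely many parameters, its spectrum imposes infinitely many equations on them, so one expects coincidences between different shapes to be rare, even where they occur. Wolpert confirmed this for closed hyperbolic surfaces \cite{Wo}. The shape of a plane domain has infinitely many parameters, and counting equations is no longer a guide. We show that among convex domains the expectation is nevertheless correct.

Let $\cK$ be the set of \emph{convex domains}, that is, compact convex subsets of $\RR^2$ with nonempty interior. With the Hausdorff metric $d_H$ it is locally compact, hence a Baire space. Let $\lambda_1(\Om)<\lambda_2(\Om)\le\cdots$ be the Dirichlet eigenvalues of the interior of $\Om\in\cK$. Two domains are \emph{isospectral} if these sequences agree. We call $\Om$ \emph{audible} if every $\Om'\in\cK$ isospectral to $\Om$ is congruent to $\Om$.

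\begin{maintheo}
The audible domains form a dense $G_\delta$ subset of $\cK$.
\end{maintheo}

The competitor $\Om'$ is an arbitrary convex domain. It need not be generic, smooth, symmetric or close to $\Om$.

Kac asked whether a plane domain is determined by its spectrum \cite{Ka}. Gordon, Webb and Wolpert showed that it need not be \cite{GWW}, with examples that are not convex. Convex counterexamples exist in dimension four and higher \cite{Ur,GW}. For convex plane domains the question comes in three strengths.

\begin{ques}\label{q.kac}
Consider the set of audible domains.
\begin{enumerate}
\item Is it dense in $\cK$?
\item Is it residual in $\cK$?
\item Is it all of $\cK$?
\end{enumerate}
\end{ques}

The Main Theorem answers the first two parts affirmatively. We do not address the third.

Earlier uniqueness theorems concern special families. The disc is determined by its spectrum \cite{Ka}, as are certain nearly circular ovals \cite{Wa}. Ellipses of small eccentricity are determined among smooth domains \cite{HZ}. Zelditch proved that generic analytic domains with a reflection symmetry are determined within that class \cite{Ze}. Triangles are determined among triangles \cite{Du,GM}, and non-obtuse trapezoids among such trapezoids \cite{HLR2}. The result closest to ours is due to Enciso and G\'omez-Serrano \cite{EG}: regular polygons, and certain polygons with one exceptional angle, are determined among piecewise smooth convex domains. None of these families is dense in $\cK$, and to our knowledge even the first part of Question~\ref{q.kac} was open. See \cite{DH} for a survey.

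\subsection{The set of audible domains}

The generic element of $\cK$ is strictly convex with $C^1$ boundary \cite{Kl}, so every convex domain can be approximated by audible domains of this kind. The proof also gives explicit audible domains (Proposition~\ref{p.marked}). For every large $n$ they fill a nonempty open set in the space of convex $n$-gons. Finally, finitely many approximate eigenvalues suffice to recognize a generic domain to any prescribed accuracy. Put
$$\bar d(\Om,\Om')=\min\{d_H(\Om,\iota\,\Om'):\ \iota\text{ is an isometry of }\RR^2\}.$$

\begin{coro}\label{c.finite}
For a generic $\Om\in\cK$ and every $\eps>0$ there is $N\geq1$ such that any $\Om'\in\cK$ with $|\lambda_j(\Om')-\lambda_j(\Om)|<1/N$ for all $j\le N$ satisfies $\bar d(\Om,\Om')<\eps$.
\end{coro}

Our argument uses the Dirichlet condition, the dimension and the convexity of the competitor in an essential way. It says nothing about any individual smooth domain. This leaves the following questions.

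\begin{ques}
\begin{enumerate}
\item Is the generic convex domain determined among all Lipschitz domains?
\item Does the Main Theorem hold for smooth convex domains with the $C^\infty$ topology?
\item Does it hold for the Neumann spectrum, or for convex bodies in $\RR^d$ with $d\geq3$?
\end{enumerate}
\end{ques}

\subsection{On the method}

\subsubsection{A strategy from generic dynamics}

The plan of the proof comes from the theorem of Bonatti, Crovisier and Wilkinson that a $C^1$-generic diffeomorphism commutes only with its own powers \cite{BCW}. That statement has the same form as ours: a generic object has no partners other than the obvious ones. We borrow three features of their solution.

First, it is enough to exclude partners for a dense set of objects, which may be far from generic, provided that the partners are sought in a class with good compactness properties. Semicontinuity then gives a residual set. Second, on the dense set one gives each of many small pieces an invariant of its own, so that a partner has to match the pieces one by one. Third, a global argument rules out extra pieces and assembles the local identifications.

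In \cite{BCW} the pieces are orbits, distinguished by their distortion, and the compact classes consist of bi-Lipschitz maps. Here the pieces are the sides of a polygon, distinguished by their lengths, and compactness comes from Blaschke's selection theorem. The price of compactness is that polygons must be compared with convex domains of no further regularity.

\subsubsection{Erosion by a Brownian loop}

Kac expressed the heat trace through Brownian loops. For a convex domain only the convex hull of the loop matters, an observation used by Goldman \cite{Go}. The heat trace is then the mean area of an \emph{erosion} of the domain. Areas of erosions were studied by Matheron \cite{Ma}. The fact we need is that their third differences are nonnegative.

This positivity shows that one can hear whether a convex domain is a polygon. For piecewise smooth domains the heat invariants detect corners and curved arcs \cite{LR,EG}, but a general convex domain has no such expansion.

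\subsubsection{One side at a time}

Each side of a polygon carries a closed diffractive orbit, running from one endpoint to the other and back. Diffractive orbits have been used in inverse spectral problems in \cite{Du,Hi,HLR1}, and \cite{HLR1} uses an orbit along a side under the Neumann condition. We compute the contribution of a side under the Dirichlet condition. The tools are the classical idea of expanding in multiple reflections \cite{BB} and a Sommerfeld integral for a wedge \cite{So}. The contributions of different sides have the same sign, so they cannot cancel in a competitor.

\subsection{Local and global: how the proof is organized}

We work with polygons that have small exterior angles and sides of comparable but distinct lengths.
\begin{itemize}
\item The local part shows that a convex domain isospectral to such a polygon is itself a polygon (Theorem~A), and that it has a side of each of the given lengths (Theorem~B).
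\item The global part uses the perimeter to show that there are no other sides. Theorem~B then gives the two angles at the ends of each side, and these labels allow only one way of putting the sides together.
\end{itemize}
Section~\ref{s.strategy} deduces the Main Theorem from Theorems A and B. Theorem~A is proved in Section~\ref{s.polygon}. Section~\ref{s.sides} reduces Theorem~B to a computation for a single side, which is carried out in Section~\ref{s.wedge}.

\section{The local and global arguments}\label{s.strategy}

\subsection{Background on the heat trace}

We write $|\cdot|$ for area and $\per$ for perimeter. The \emph{heat trace} of $\Om$ is $Z_\Om(t)=\sum_j e^{-t\lambda_j(\Om)}$.

For a convex polygon $P$ we denote the side lengths, in counterclockwise order, by $\ell_1,\dots,\ell_n$. The exterior angles at the ends of side $i$ are $\alpha_i,\alpha_{i+1}\in(0,\pi)$, with indices modulo $n$. By van den Berg and Srisatkunarajah \cite{BS}, there is $\delta>0$ such that, as $t\to0$,
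\begin{equation}\label{e.vdb}
Z_P(t)=\frac{|P|}{4\pi t}-\frac{\per P}{8\sqrt{\pi t}}+\frac16+\sum_i\frac{\alpha_i^2}{24\pi(\pi-\alpha_i)}+O(e^{-\delta/t}).
\end{equation}
We have rewritten their constant term $\sum(\pi^2-\theta_i^2)/(24\pi\theta_i)$ using $\theta_i=\pi-\alpha_i$ and $\sum\alpha_i=2\pi$.

Brownian motion will always have generator $\Delta$. Let $\gamma\colon[0,1]\to\RR^2$ be the Brownian bridge from $0$ to $0$, and let $K$ be its convex hull. For a compact convex set $C$ containing $0$, the \emph{erosion} of $\Om$ by $C$ is
$$\Om\ominus C=\{x: x+C\subset\Om\}.$$
The Dirichlet heat kernel at $(x,x)$ is $(4\pi t)^{-1}$ times the probability that $x+\sqrt t\,\gamma$ stays in the interior of $\Om$. Integrating over $x$ and using convexity, we get
\begin{equation}\label{e.kac}
Z_\Om(t)=\frac1{4\pi t}\,\EE\,|\Om\ominus\sqrt t\,K|.
\end{equation}

We use two standard facts about Gaussian measures \cite{Bo}. Let $\|\cdot\|$ be the uniform norm on loops based at $0$, and let $I(c)=\frac14\int_0^1|c'|^2$. The Cameron--Martin formula gives, for $I(c)<\infty$ and $\eta,s>0$,
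\begin{equation}\label{e.cm}
\PP(\|s\gamma-c\|<\eta)\geq e^{-I(c)/s^2}\,\PP(\|s\gamma\|<\eta).
\end{equation}
The large deviation upper bound says that $\limsup_{s\to0}s^2\log\PP(s\gamma\in\mathcal C)\le-\inf_{\mathcal C}I$ for every closed set $\mathcal C$ of loops. If all loops in $\mathcal C$ have length at least $2D$, then $\inf_{\mathcal C}I\geq D^2$. Since $\|\gamma\|$ has moments of all orders, H\"older's inequality gives in this case, for each $D'\in(0,D)$,
\begin{equation}\label{e.ld}
\EE\big[(1+\|\gamma\|^2)\,\mathbf 1_{\{\sqrt t\gamma\in\mathcal C\}}\big]=O(e^{-D'^2/t})\qquad\text{uniformly in }t>0.
\end{equation}

\subsection{The first local result: hearing a polygon}

\begin{theoA}[Polygons]
A domain $\Om\in\cK$ is a polygon if and only if there are $a,b,c\in\RR$ and $\delta>0$ such that
$$Z_\Om(t)=at^{-1}+bt^{-1/2}+c+O(e^{-\delta/t})\qquad\text{as }t\to0.$$
In particular, a convex domain isospectral to a convex polygon is a polygon.
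\end{theoA}

\subsection{The second local result: hearing the sides}

\begin{theoB}[Sides]
There exist $\alpha_*\in(0,\frac1{10}]$ and bounded continuous functions $m_{\alpha,\beta}\colon(0,\infty)\to\RR$, for $\alpha,\beta\in(0,\alpha_*]$, with the following properties.
\begin{enumerate}
\item The function $m_{\alpha,\beta}$ vanishes on $(0,2]$ and is smooth on $(2,\infty)$. As $s\downarrow2$,
$$m_{\alpha,\beta}(s)=A(\alpha,\beta)(s-2)^2+B(\alpha,\beta)(s-2)^3+O((s-2)^4).$$
Here $A(\alpha,\beta)>0$, and the two numbers $A(\alpha,\beta)$, $B(\alpha,\beta)$ determine the unordered pair $\{\alpha,\beta\}$.
\item For a convex polygon $P$ with exterior angles at most $\alpha_*$, let
$$M_P(\sigma)=\sum_i\ell_i^{-1}\,m_{\alpha_i,\alpha_{i+1}}(\sigma/\ell_i).$$
If two such polygons $P,Q$ are isospectral and all their sides have length at least $\ell$, then $M_P=M_Q$ on $(0,\frac{14}5\ell)$.
\end{enumerate}
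\end{theoB}

\subsection{Checking that a dense set of polygons is audible}

\begin{defi}
A convex polygon is \emph{marked} if:
\begin{itemize}
\item[(M1)] $\sum\alpha_i^2<\alpha_*^2/2$;
\item[(M2)] the side lengths are pairwise distinct, and $\max\ell_i<\frac43\min\ell_i$;
\item[(M3)] the exterior angles are pairwise distinct.
\end{itemize}
\end{defi}

\begin{lemma}\label{l.dense}
Marked polygons are dense in $\cK$.
\end{lemma}

\begin{proof}
It is enough to approximate a smooth domain with positive curvature. Inscribe a polygon whose $n$ vertices are equally spaced in arc length. As $n\to\infty$ it converges to the domain, the ratio of its longest to its shortest side tends to $1$, and its exterior angles are $O(1/n)$. So (M1) and the inequality in (M2) hold for large $n$.

For $i\neq j$, the differences $\ell_i-\ell_j$ and $\alpha_i-\alpha_j$ are analytic functions of the vertices. They are not locally constant, because one can move a vertex so as to change one of the two terms and not the other. An arbitrarily small perturbation makes all of them nonzero.
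\end{proof}

\begin{prop}\label{p.marked}
Every marked polygon is audible.
\end{prop}

\begin{proof}
Let $P$ be marked and let $Q\in\cK$ be isospectral to $P$. By Theorem~A, $Q$ is a polygon. By \eqref{e.vdb} it has the same perimeter as $P$, and each of its exterior angles $\beta$ satisfies
$$\frac{\beta^2}\pi\le\sum_i\frac{\alpha_i^2}{\pi-\alpha_i}\le\frac{\alpha_*^2}{2(\pi-\alpha_*)}\le\frac{\alpha_*^2}{\pi}.$$
Hence Theorem~B applies to $P$ and $Q$.

Let $\ell$ and $\ell'$ be the lengths of the shortest sides of $P$ and $Q$. If $\ell'<\ell$, then just to the right of $2\ell'$ we have $M_P=0<M_Q$. This contradicts Theorem~B, applied with the lower bound $\ell'$. So $\ell'\geq\ell$, and $M_P=M_Q$ on $(0,\frac{14}5\ell)$. By (M2), this interval contains all the points $2\ell_i$.

Fix $i$ and consider $M_P-M_Q$ near $2\ell_i$. The sides whose length differs from $\ell_i$ contribute a function that is smooth near this point. That function vanishes to the left of $2\ell_i$, since the remaining sides contribute nothing there. It is therefore flat at $2\ell_i$. As $P$ has only one side of length $\ell_i$, comparison of the expansions to the right of $2\ell_i$ gives
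\begin{equation}\label{e.match}
A(\alpha_i,\alpha_{i+1})=\sum A(\beta,\beta'),\qquad B(\alpha_i,\alpha_{i+1})=\sum B(\beta,\beta').
\end{equation}
The sums run over the sides of $Q$ of length $\ell_i$, and $\beta,\beta'$ are the exterior angles at the ends of such a side. Since $A>0$, the sums are not empty.

We now argue globally. The polygon $Q$ has a side of each of the distinct lengths $\ell_1,\dots,\ell_n$, and its perimeter is $\sum\ell_i$. So it has exactly one side $e_i$ of length $\ell_i$ for each $i$, and no other sides. Each sum in \eqref{e.match} then has one term, and Theorem~B shows that the angles at the ends of $e_i$ are $\alpha_i$ and $\alpha_{i+1}$.

By (M3), the value $\alpha_i$ occurs only at the ends of $e_{i-1}$ and $e_i$. A vertex of $Q$ with angle $\alpha_i$ must therefore join these two sides. Thus $P$ and $Q$ have the same cyclic sequence of sides and angles, up to orientation, and are congruent.
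\end{proof}

\subsection{Passing to a residual set by compactness}

Polygons form a meagre subset of $\cK$, so Proposition~\ref{p.marked} does not yet say anything about generic domains. Following \cite{BCW}, we use the semicontinuity of the set of partners.

Each $\lambda_j$ is continuous on $\cK$. Indeed, suppose $\Om_k\to\Om$ and $0$ is interior to $\Om$. For any $\eps\in(0,1)$ we have $(1-\eps)\Om\subset\Om_k\subset(1+\eps)\Om$ for large $k$, and eigenvalues are monotone under inclusion.

\begin{lemma}\label{l.compact}
Suppose $\Om,\Om_k\in\cK$ and $\lambda_j(\Om_k)\to\lambda_j(\Om)$ for every $j$. After translations, a subsequence of $(\Om_k)$ converges to a domain $\Om'\in\cK$ isospectral to $\Om$.
\end{lemma}

\begin{proof}
Comparison with a strip shows that the width of $\Om_k$ is at least $\pi\lambda_1(\Om_k)^{-1/2}$. The inradius of a convex plane set is at least a third of its width. So, after translations, all $\Om_k$ contain a fixed disc of radius $r>0$ centred at $0$.

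If $\Om_k$ contains a point at distance $D$ from $0$, then by convexity it contains $\lfloor D/2r\rfloor$ disjoint open discs of radius $r/2$. Thus $\lambda_j(\Om_k)$ is at most the first eigenvalue of such a disc for all $j\le D/2r$. Since $\lambda_j(\Om)\to\infty$, the $\Om_k$ are uniformly bounded. Blaschke's selection theorem and the continuity of the eigenvalues finish the proof.
\end{proof}

\begin{proof}[Proof of the Main Theorem and of Corollary~\ref{c.finite}]
Let $\mathcal F_N$ be the set of $\Om\in\cK$ that are isospectral to some $\Om'\in\cK$ with $\bar d(\Om,\Om')\geq1/N$. Suppose $\Om_k\in\mathcal F_N$ converge to $\Om\in\cK$, and let $\Om_k'$ be corresponding partners. By Lemma~\ref{l.compact}, translates of the $\Om_k'$ accumulate on a domain $\Om'$ isospectral to $\Om$, and $\bar d(\Om,\Om')\geq 1/N$. So $\mathcal F_N$ is closed.

The set of audible domains is the complement of $\bigcup_N\mathcal F_N$, hence a $G_\delta$. It is dense by Lemma~\ref{l.dense} and Proposition~\ref{p.marked}.

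If the conclusion of the corollary failed for some $\Om$ and $\eps$, Lemma~\ref{l.compact} would give a domain $\Om'$ isospectral to $\Om$ with $\bar d(\Om,\Om')\geq\eps$. So the conclusion holds for every audible $\Om$.
\end{proof}

\section{Hearing a polygon: reduction to erosion by a segment}\label{s.polygon}

In this section we prove Theorem~A. One implication is \eqref{e.vdb}. For the other, fix $\Om\in\cK$, with inradius $r$. For a compact convex set $C\ni0$, consider the third difference
$$T_\Om(C)=|\Om\ominus C|-3\,|\Om\ominus\tfrac23C|+3\,|\Om\ominus\tfrac13C|-|\Om|.$$

It satisfies $|T_\Om|\le4|\Om|$, and it is continuous in $C$. To see the latter, suppose $d_H(C,C')\le\eta$. Then $\Om\ominus C'$ contains the erosion of $\Om\ominus C$ by the disc of radius $\eta$. Hence $|\Om\ominus C'|\geq|\Om\ominus C|-\eta\per\Om$, and the same holds with $C$ and $C'$ exchanged.

\subsection{Reduction to two geometric statements}

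\begin{prop}\label{p.positive}
If $\diam C<r$, then $T_\Om(C)\geq0$.
\end{prop}

\begin{prop}\label{p.segment}
If $\Om$ is not a polygon, then for every $\eps\in(0,r)$ there is a vector $v$ with $|v|<\eps$ such that $T_\Om([0,v])>0$.
\end{prop}

\begin{proof}[Proof of Theorem A from Propositions~\ref{p.positive} and~\ref{p.segment}]
Suppose that $Z_\Om$ has an expansion as in the theorem. By \eqref{e.kac}, the function $s\mapsto\EE|\Om\ominus sK|$ equals a quadratic polynomial up to $O(e^{-\delta/s^2})$. It is continuous at $s=0$, so the constant term of this polynomial is $|\Om|$. Third differences annihilate quadratic polynomials, and so
\begin{equation}\label{e.small}
\EE\,T_\Om(sK)=O(e^{-\delta/s^2})\qquad\text{as }s\to0.
\end{equation}

Assume that $\Om$ is not a polygon. Choose $v$ with $|v|^2<\min(\delta,r^2/2)$ and $T_0:=T_\Om([0,v])>0$. The loop $c$ that goes straight from $0$ to $v$ and back at constant speed has $I(c)=|v|^2$. By continuity there is $\eta>0$ such that $T_\Om(sK)\geq T_0/2$ whenever $\|s\gamma-c\|<\eta$. By \eqref{e.cm}, this event has probability at least $\frac12e^{-|v|^2/s^2}$ for small $s$.

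By Proposition~\ref{p.positive}, $T_\Om(sK)$ can be negative only if $\diam(sK)\geq r$. By \eqref{e.ld}, this has probability $O(e^{-r^2/2s^2})$. Thus
$$\EE\,T_\Om(sK)\geq\tfrac14T_0\,e^{-|v|^2/s^2}-O(e^{-r^2/2s^2}),$$
which contradicts \eqref{e.small}.
\end{proof}

\subsection{Third differences are nonnegative}\label{ss.signed}

We recall some elementary formulas. Let $u_1,\dots,u_n$ be the outer unit normals of a convex polygon, in counterclockwise order. Given $p\in\RR^n$, the successive intersections of the lines $\{x\cdot u_i=p_i\}$ define a closed polygonal line. Its signed side lengths $L_i(p)$ are linear in $p$. Its signed area $\cA(p)=\frac12\sum p_iL_i(p)$ is a quadratic form, with $\partial\cA/\partial p_i=L_i(p)$.

If all $L_i(p)\geq0$, the polygonal line bounds the convex set $\bigcap_i\{x\cdot u_i\le p_i\}$, whose area is then $\cA(p)$. This is the case when $p_i=h_C(u_i)$, where $h_C$ is the support function of a compact convex set $C$.

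\begin{proof}[Proof of Proposition~\ref{p.positive}]
Choose convex polygons decreasing to $\Om$. Their inradii are at least $r$, and their erosions decrease to those of $\Om$. So we may assume that $\Om=\bigcap_i\{x\cdot u_i\le p_i\}$ is a polygon. For $s\in[0,1]$ the set
$$\Om_s=\Om\ominus sC=\bigcap_i\{x\cdot u_i\le p_i-s\,h_C(u_i)\}$$
is a polygon with nonempty interior. Let $\ell_i(s)\geq0$ be the length of its intersection with the $i$th line. This is a continuous function of $s$. Let $J(s)=\{i:\ell_i(s)>0\}$.

For $s'>s$ we have $\Om_{s'}=\Om_s\ominus(s'-s)C$, because $C$ is convex. Hence $\Om_{s'}$ is cut out by the inequalities with $i\in J(s)$, and $J(s')\subset J(s)$. So $[0,1]$ splits into finitely many intervals on which $J(s)$ is a fixed set $J$.

Apply the formulas above to the normals $(u_i)_{i\in J}$. On such an interval $\psi(s)=|\Om_s|$ is a quadratic polynomial, and
$$\psi'(s)=-\sum_ih_C(u_i)\,\ell_i(s),\qquad \psi''(s)=2\,\Big|\bigcap_{i\in J}\{x\cdot u_i\le h_C(u_i)\}\Big|.$$
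The first formula shows that $\psi$ is $C^1$ on $[0,1]$. The second shows that $\psi''$ is nondecreasing, since $J$ decreases. Thus $\psi'$ is convex, and
\begin{equation}\label{e.third}
T_\Om(C)=\int_0^{1/3}\big[\psi'(s+\tfrac23)-2\psi'(s+\tfrac13)+\psi'(s)\big]\,ds\geq0.\qedhere
\end{equation}
\end{proof}

\subsection{Choice of the segment}

\begin{proof}[Proof of Proposition~\ref{p.segment}]
The boundary of $\Om$ contains finitely many maximal segments of length at least $\eps$. They do not cover it, since $\Om$ is not a polygon. Only countably many boundary points are corners. We may therefore choose a boundary point that has a unique supporting line and lies on none of these segments. Take coordinates in which this line is $\{y=0\}$ and $\Om\subset\{y\geq0\}$.

Let $c(y)$ be the length of the horizontal chord of $\Om$ at height $y$. This function is concave and continuous on its interval of definition, and $c(0)<\eps<\max c$. Choose $b\in(c(0),\eps)$ and let $v=(b,0)$. Then
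$$\psi(s):=|\Om\ominus s[0,v]|=\int(c(y)-sb)_+\,dy,\qquad\psi'(s)=-b\,\big(y_+(sb)-y_-(sb)\big),$$
where $[y_-(\sigma),y_+(\sigma)]=\{y:c(y)\geq\sigma\}$. On $[0,b]$ the function $y_-$ is convex, $y_+$ is concave, and both are continuous.

We have $y_-(0)=0<y_-(b)$. We also have $y_-(\sigma)=o(\sigma)$ as $\sigma\to0$. If $c(0)>0$, this is because $y_-$ vanishes on $[0,c(0)]$. If $c(0)=0$, it is because the supporting line is unique, so that $c(y)/y\to\infty$ as $y\to0$.

Hence $y_-$ is not affine on $[0,b]$, and $\psi'$ is convex but not affine on $[0,1]$. It then fails to be affine on at least one of $[0,\frac23]$ and $[\frac13,1]$. The integrand in \eqref{e.third} is continuous, nonnegative, and positive at $s=0$ or at $s=\frac13$. So $T_\Om([0,v])>0$.
\end{proof}

\section{Hearing the sides: reduction to a single side}\label{s.sides}

\subsection{The contribution of a side}\label{ss.side}

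Let $\ell>0$ and $\alpha,\beta\in(0,\frac1{10}]$. Let $H=\{y>0\}$ be the upper half-plane, and let
$$W_\alpha=\{(\varrho\cos\theta,\varrho\sin\theta):\varrho>0,\ 0<\theta<\pi-\alpha\}.$$
With $\iota(x,y)=(\ell-x,y)$, define
$$O_1=H\setminus W_\alpha\subset\{x\le0\},\qquad O_2=\iota(H\setminus W_\beta)\subset\{x\geq\ell\}.$$
The region $H\setminus(O_1\cup O_2)$ is bounded by a side of length $\ell$ and two rays, which make exterior angles $\alpha$ and $\beta$ with it.

For a compact convex set $C$, let $\tau_{\ell,\alpha,\beta}(C)$ be the area of the set of points $z$ such that $z+C$ lies in $H$ and meets both $O_1$ and $O_2$. This set is empty or a triangle, with base at most a constant times $\diam C$ and base angles $\alpha,\beta$. It is empty if $\diam C<\ell$. The \emph{contribution of the side} is
$$S_{\ell,\alpha,\beta}(t)=\frac1{4\pi t}\,\EE\,\tau_{\ell,\alpha,\beta}(\sqrt t\,K).$$
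By \eqref{e.ld}, it is bounded and is exponentially small as $t\to0$.

Theorem~B follows from the next two propositions.

\begin{prop}\label{p.sum}
Let $P$ be a convex polygon with exterior angles at most $\frac1{10}$ and sides of length at least $\ell$. There are $a,b,c\in\RR$ such that, uniformly in $t>0$,
$$Z_P(t)=at^{-1}+bt^{-1/2}+c+\sum_iS_{\ell_i,\alpha_i,\alpha_{i+1}}(t)+O(e^{-2\ell^2/t}).$$
\end{prop}

\begin{prop}\label{p.side}
There exist $\alpha_*\in(0,\frac1{10}]$ and bounded continuous functions $m_{\alpha,\beta}$ that satisfy part 1 of Theorem~B and such that, for $\ell>0$ and $\alpha,\beta\in(0,\alpha_*]$,
$$\int_0^\infty e^{-\kappa^2t}S_{\ell,\alpha,\beta}(t)\,\frac{dt}t=\int_0^\infty e^{-\kappa\ell s}m_{\alpha,\beta}(s)\,ds+O(e^{-3\kappa\ell})\qquad\text{as }\kappa\to+\infty.$$
\end{prop}

We shall use twice the classical estimate
\begin{equation}\label{e.bessel}
\int_0^\infty e^{-\kappa^2t-D^2/t}\,\frac{dt}t=2K_0(2\kappa D)=O(e^{-2\kappa D})\qquad\text{as }\kappa\to+\infty,
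\end{equation}
where $K_0$ is the modified Bessel function.

\begin{proof}[Proof of Theorem B from Propositions~\ref{p.sum} and~\ref{p.side}]
Only part 2 remains. Apply Proposition~\ref{p.sum} to $P$ and to $Q$. Letting $t\to0$ shows that the coefficients $a,b,c$ are the same for both. So the sums of the contributions of their sides differ by $O(e^{-2\ell^2/t})$.

Put $M=M_P-M_Q$ and $\Lambda=\frac{14}5\ell$. Since $\Lambda<2\sqrt2\,\ell$, Proposition~\ref{p.side} and \eqref{e.bessel} give
$$\int_0^\infty e^{-\kappa\sigma}M(\sigma)\,d\sigma=O(e^{-\kappa\Lambda}).$$
As $M$ is bounded, the same estimate holds for the integral over $[0,\Lambda]$. The entire function
$$\Phi(z)=\int_0^\Lambda e^{z(\Lambda-\sigma)}M(\sigma)\,d\sigma$$
is therefore bounded on the positive real axis. It is also bounded on $\{\operatorname{Re}z\le0\}$, and it has exponential type. By the Phragm\'en--Lindel\"of principle in the two remaining quadrants, it is bounded, hence constant. It tends to $0$ as $z\to-\infty$, so $\Phi=0$. Injectivity of the Fourier transform gives $M=0$ on $(0,\Lambda)$.
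\end{proof}

\subsection{Erosion of a polygon by a small set}

Write $P=\bigcap_i\{x\cdot u_i\le p_i\}$ and use the notation of Section~\ref{ss.signed}. For a compact convex set $C\ni0$, let $h(C)=(h_C(u_i))_i\in\RR^n$. Let $\tau_i(C)$ be the area of the set of $z$ such that $z+C$ lies in the $i$th half-plane and in neither of the two neighbouring ones. After an isometry taking side $i$ to $[0,\ell_i]\times\{0\}$, this is the quantity $\tau_{\ell_i,\alpha_i,\alpha_{i+1}}$ defined above.

\begin{lemma}\label{l.erosion}
Under the hypotheses of Proposition~\ref{p.sum}, if $\diam C<\frac32\ell$, then
$$|P\ominus C|=\cA(p-h(C))+\sum_i\tau_i(C).$$
\end{lemma}

\begin{proof}
Let $C^+$ be the polygon circumscribed about $C$ with normals $u_i$. Its side lengths are $w_i=L_i(h(C))\geq0$. The two sides at a vertex of $C^+$ both touch $C$, and they meet at an angle of at least $\pi-\frac1{10}$. So the vertex is within $\frac12\tan(\frac1{20})\diam C$ of $C$. Projecting three consecutive sides onto the direction of the middle one, we obtain
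\begin{equation}\label{e.three}
w_{i-1}+w_i+w_{i+1}\le\frac{1+\tan(1/20)}{\cos(1/10)}\,\diam C<2\ell.
\end{equation}

Put $q=p-h(C)$, so that $P\ominus C=\bigcap_i\{x\cdot u_i\le q_i\}$. The closed polygonal line associated with $q$ has signed side lengths $b_i=\ell_i-w_i$. Call side $i$ \emph{reversed} if $b_i<0$. In that case $w_i>\ell$, so by \eqref{e.three} two reversed sides have cyclic distance at least $3$.

The set whose area is $\tau_i(C)$ is
$$\{z\cdot u_i\le q_i,\quad z\cdot u_{i-1}>q_{i-1},\quad z\cdot u_{i+1}>q_{i+1}\}.$$
It is nonempty exactly when side $i$ is reversed, that is, when the intersection point of lines $i-1$ and $i+1$ lies strictly inside the $i$th half-plane. It is then a triangle with base $|b_i|$ and base angles $\alpha_i,\alpha_{i+1}$. Its other two sides have length at most $|b_i|$, and the polygonal line runs around it clockwise.

Remove all these triangles from the polygonal line. This deletes the reversed sides and adds $\sum\tau_i(C)$ to the signed area. A side $j$ adjacent to a reversed side $i$ is adjacent to no other reversed side, and its new length is at least
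$$b_j+b_i=\ell_j+\ell_i-w_j-w_i>0.$$
So all remaining sides have nonnegative length, and the new polygonal line bounds the intersection of the remaining half-planes. Each deleted half-plane contains the intersection of its two neighbours. Therefore this convex set is $P\ominus C$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.sum}]
The difference between the two sides of the identity in Lemma~\ref{l.erosion} vanishes if $\diam C<\frac32\ell$. Otherwise it is bounded by a constant times $(\diam C)^2$.

Take $C=\sqrt t\,K$, take expectations, and divide by $4\pi t$. A loop of diameter at least $\frac32\ell$ has length at least $3\ell$, so by \eqref{e.ld} the error is $O(e^{-2\ell^2/t})$. The expectation of $\cA(p-\sqrt t\,h(K))$ is a quadratic polynomial in $\sqrt t$. The law of $K$ is invariant under orthogonal maps, so $\tau_i$ contributes $S_{\ell_i,\alpha_i,\alpha_{i+1}}(t)$. Now apply \eqref{e.kac}.
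\end{proof}

\section{A single side: scattering between two wedges}\label{s.wedge}

It remains to prove Proposition~\ref{p.side}. We keep the notation of Section~\ref{ss.side} and write $S=S_{\ell,\alpha,\beta}$.

\subsection{Reduction to one round trip}

For $j=1,2$, let $V_j=H\setminus O_j$. This is a wedge, and we denote its slanted edge by $\Gamma_j$. Note that $\Gamma_1\subset V_2$ and $\Gamma_2\subset V_1$.

Let $p_j(t,\zeta,\zeta')$ be the Dirichlet heat kernel of $V_j$. For Brownian motion started at $\zeta\in V_j$, let $q_j(t,\zeta,z)$ be the joint density of the time $t$ and the point $z\in\Gamma_j$ of first exit from $V_j$, with respect to $dt$ and arc length $dz$. For $\kappa>0$ put
$$\Pi_j(\zeta,z)=\int_0^\infty e^{-\kappa^2t}q_j(t,\zeta,z)\,dt.$$

\begin{lemma}\label{l.trip}
As $\kappa\to+\infty$,
$$\int_0^\infty e^{-\kappa^2t}S(t)\,\frac{dt}t=\int_{\Gamma_1}\int_{\Gamma_2}\Pi_1(z_2,z_1)\,\Pi_2(z_1,z_2)\,dz_2\,dz_1+O(e^{-3\kappa\ell}).$$
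\end{lemma}

\begin{proof}
For each base point $\zeta$, give the Brownian loops $\zeta+\sqrt t\,\gamma$ total mass $(4\pi t)^{-1}$, and integrate over $\zeta$. Then $S(t)$ is the mass of the loops that stay in $H$ and visit both $O_1$ and $O_2$. Record the successive visits of such a loop, starting from the base point, as a word in the letters $1,2$ with no letter repeated consecutively. Let $S_0(t)$ be the mass of the loops whose word is $12$, $21$, $121$ or $212$.

Suppose the word has at least four letters. Then $\sqrt t\,\gamma$ passes through four points in cyclic order with successive distances at least $\ell$. This is a closed condition on loops, and it forces length at least $4\ell$. The area of the admissible base points is at most $\tau_{\ell,\alpha,\beta}(\sqrt t\,K)$, which is bounded by a constant times $t\|\gamma\|^2$. So \eqref{e.ld} gives
$$0\le S(t)-S_0(t)=O(e^{-3\ell^2/t}).$$
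By \eqref{e.bessel}, we may replace $S$ by $S_0$ in the statement.

The words $21$ and $121$ describe the following event. The loop starts in $V_2$ and exits it at a point $z_2\in\Gamma_2$. From there it exits $V_1$ at a point $z_1\in\Gamma_1$. It then returns to its base point inside $V_2$. By the strong Markov property, the mass of this event is the integral of
$$q_2(t_1,\zeta,z_2)\;q_1(t_2,z_2,z_1)\;p_2(t_3,z_1,\zeta)$$
over $\zeta\in V_2$, $z_1\in\Gamma_1$, $z_2\in\Gamma_2$, and positive times with $t_1+t_2+t_3=t$. By the Markov property again,
$$\int_{V_2}p_2(t_3,z_1,\zeta)\,q_2(t_1,\zeta,z_2)\,d\zeta=q_2(t_1+t_3,z_1,z_2).$$
Setting $s=t_1+t_3$, we find that the mass is
$$\int_{\Gamma_1}\int_{\Gamma_2}\int_0^t s\;q_2(s,z_1,z_2)\,q_1(t-s,z_2,z_1)\,ds\,dz_2\,dz_1.$$

The words $12$ and $212$ give the same integral with the factor $t-s$ in place of $s$. Hence $S_0(t)/t$ is the integral over $\Gamma_1\times\Gamma_2$ of the convolution of $q_1$ and $q_2$ in time. All integrands are nonnegative, and taking Laplace transforms proves the lemma.
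\end{proof}

\subsection{Reflection by one wedge}

Fix $\kappa>0$. For $u\in\RR$, the functions
$$e^\pm_u(x,y)=e^{\pm\kappa x\cosh u}\sin(\kappa y\sinh u)$$
solve $\Delta e=\kappa^2e$ and vanish on $\{y=0\}$. Put $\Theta=\pi-\alpha$ and $\nu=\pi/\Theta\in(1,2)$, and define
$$k(w)=\frac{-\nu\sin\pi\nu}{\cosh\nu w-\cos\pi\nu},\qquad R_\alpha(u,v)=\frac{k(v-u)-k(v+u)}{2\pi}.$$
The function $R_\alpha$ is bounded and analytic on $\RR^2$, symmetric, and odd in each variable. It does not depend on $\kappa$. Recall that $V_1=W_\alpha$.

\begin{lemma}\label{l.wedge}
There is a function $a_\alpha(v,z)$ on $(0,\infty)\times\Gamma_1$, with $\int_{\Gamma_1}|a_\alpha(v,z)|\,dz=O(\cosh v)$, such that:
\begin{enumerate}
\item for $\zeta$ in the quadrant $\{x>0,\ y>0\}$,
$$\Pi_1(\zeta,z)=\int_0^\infty a_\alpha(v,z)\,e^-_v(\zeta)\,dv;$$
\item for all $u,v>0$,
$$\int_{\Gamma_1}a_\alpha(v,z)\,e^+_u(z)\,dz=R_\alpha(u,v).$$
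\end{enumerate}
\end{lemma}

\begin{proof}
A path from the quadrant to $\Gamma_1$ inside $W_\alpha$ first crosses the positive $y$-axis. The Poisson kernel of $\Delta-\kappa^2$ in the quadrant, at the point $(0,y')$ of that axis, is
$$\frac2\pi\int_0^\infty e^{-x\sqrt{\kappa^2+\xi^2}}\sin(\xi y)\sin(\xi y')\,d\xi.$$
The strong Markov property and the substitution $\xi=\kappa\sinh v$ give part 1, with
$$a_\alpha(v,z)=\frac{2\kappa\cosh v}\pi\int_0^\infty\sin(\kappa y'\sinh v)\,\Pi_1((0,y'),z)\,dy'.$$
The point $(0,y')$ is at distance $y'\cos\alpha$ from the line containing $\Gamma_1$. Hence $\int_{\Gamma_1}\Pi_1((0,y'),z)\,dz\le e^{-\kappa y'\cos\alpha}$. This gives the bound on $a_\alpha$ and justifies the exchange of integrals.

For part 2, we solve a Dirichlet problem in $W_\alpha$ by a Sommerfeld integral. The poles of $k$ are the points $\pm i\pi+2i\Theta j$, $j\in\mathbb Z$. The only one with $0\le\operatorname{Im}w\le\Theta$ is $i(\pi-2\alpha)$. It lies above the line $\operatorname{Im}w=\pi/2$, and the residue there is $-i$. Also, $k$ decays exponentially as $\operatorname{Re}w\to\pm\infty$.

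In polar coordinates, for $\varrho\geq0$ and $0\le\theta\le\Theta$, define
$$U(\varrho,\theta)=\frac1{2\pi}\int_{\operatorname{Im}w=\eta}e^{-\kappa\varrho\cosh(w-i\theta)}\,k(w-u)\,dw,$$
where $\eta\in\{0,\pi/2\}$ is chosen so that $|\theta-\eta|<\pi/2$. The exponential has modulus at most $1$. When both choices of $\eta$ are allowed, they agree by Cauchy's theorem. So $U$ is bounded and continuous on the closure of $W_\alpha$. Since $\varrho\cosh(w-i\theta)=x\cosh w-iy\sinh w$, it solves $\Delta U=\kappa^2U$ in $W_\alpha$.

For $\theta=0$, the function $U$ is real. For $\theta=\Theta$, move the contour from $\operatorname{Im}w=\pi/2$ up to $\operatorname{Im}w=\Theta$. On the new contour the integrand is real, because $\nu\Theta=\pi$. The pole contributes
$$e^{-\kappa\varrho\cosh(u-i\alpha)}=e^{\kappa x\cosh u+i\kappa y\sinh u},\qquad (x,y)=(-\varrho\cos\alpha,\varrho\sin\alpha).$$
Thus $\operatorname{Im}U$ is a bounded solution that vanishes on the horizontal edge and equals $e_u^+$ on $\Gamma_1$. By optional stopping,
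$$\operatorname{Im}U(\zeta)=\int_{\Gamma_1}\Pi_1(\zeta,z)\,e^+_u(z)\,dz.$$

In the quadrant we can take $\eta=0$. Since $e_v^-$ is odd in $v$ and $k$ is even,
$$\operatorname{Im}U=\frac1{2\pi}\int_\RR e_v^-\,k(v-u)\,dv=\int_0^\infty R_\alpha(u,v)\,e_v^-\,dv.$$
Compare these two formulas at a fixed $x>0$, using part 1. Uniqueness of the sine transform in $y$ gives part 2.
\end{proof}

The kernel $\Pi_2$ is obtained from the kernel of $W_\beta$ by the reflection $\iota$. Moreover $e_u^-\circ\iota=e^{-\kappa\ell\cosh u}e_u^+$. Insert part 1 of Lemma~\ref{l.wedge} for both wedges, and then apply part 2. We obtain
\begin{equation}\label{e.trace}
\begin{split}
\int_{\Gamma_1}\int_{\Gamma_2}&\Pi_1(z_2,z_1)\,\Pi_2(z_1,z_2)\,dz_2\,dz_1\\
&=\int_0^\infty\!\!\int_0^\infty R_\alpha(u,v)\,R_\beta(u,v)\,e^{-\kappa\ell(\cosh u+\cosh v)}\,du\,dv.
\end{split}
\end{equation}
Fubini's theorem applies because of the bound on $a_\alpha$ and $a_\beta$, and because $|e_u^+|\le1$ on $\{x\le0\}$.

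\subsection{Recovering the angles: choice of $\alpha_*$}

\begin{proof}[Proof of Proposition~\ref{p.side}]
In \eqref{e.trace}, substitute $\xi=2\sinh(u/2)$ and $\eta=2\sinh(v/2)$. Then $\cosh u+\cosh v=2+\frac12(\xi^2+\eta^2)$. Let
$$F(\xi,\eta)=\frac{R_\alpha(u,v)\,R_\beta(u,v)}{\sqrt{(1+\xi^2/4)(1+\eta^2/4)}}.$$
In polar coordinates, the right side of \eqref{e.trace} becomes $\int_0^\infty e^{-\kappa\ell s}m_{\alpha,\beta}(s)\,ds$, where $m_{\alpha,\beta}=0$ on $(0,2]$ and
$$m_{\alpha,\beta}(s)=\int_0^{\pi/2}F\big(\sqrt{2(s-2)}\cos\varphi,\ \sqrt{2(s-2)}\sin\varphi\big)\,d\varphi\qquad\text{for }s>2.$$
Together with Lemma~\ref{l.trip}, this proves the formula in the proposition. The function $m_{\alpha,\beta}$ is bounded, and it is smooth on $(2,\infty)$.

To find its behaviour at $s=2$, put $D=1-\cos\pi\nu$. We have
$$\frac1{\cosh z-\cos\pi\nu}=\frac1D-\frac{z^2}{2D^2}+\Big(\frac1{4D^3}-\frac1{24D^2}\Big)z^4+O(z^6).$$
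It follows that
$$R_\alpha(u,v)=f(\alpha)\,uv\,\big[1-g(\alpha)(u^2+v^2)+O((u^2+v^2)^2)\big],$$
where
$$f(\alpha)=-\frac{\nu^3\sin\pi\nu}{\pi D^2}>0,\qquad g(\alpha)=\nu^2\Big(\frac1D-\frac16\Big).$$
Since $u=\xi-\xi^3/24+O(\xi^5)$, and similarly for $v$,
$$F=f(\alpha)f(\beta)\,\xi^2\eta^2\Big[1-\big(g(\alpha)+g(\beta)+\tfrac5{24}\big)(\xi^2+\eta^2)+O((\xi^2+\eta^2)^2)\Big].$$
Using $\int_0^{\pi/2}\cos^2\varphi\sin^2\varphi\,d\varphi=\pi/16$, we get the expansion in part 1 of Theorem~B, with
$$A(\alpha,\beta)=\frac\pi4f(\alpha)f(\beta)>0,\qquad B(\alpha,\beta)=-2A(\alpha,\beta)\Big(g(\alpha)+g(\beta)+\frac5{24}\Big).$$
In particular $m_{\alpha,\beta}$ is continuous, and $A,B$ determine $f(\alpha)f(\beta)$ and $g(\alpha)+g(\beta)$.

The functions $f$ and $g$ are analytic near $\alpha=0$, where $\nu=1$ and $D=2$. They satisfy
$$f(0)=0,\qquad f'(0)=\frac1{4\pi},\qquad g'(0)=\frac2{3\pi}.$$
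So $g=G\circ f$ near $0$, with $G$ analytic and $G'(0)>0$. The second derivative of $x\mapsto G(e^x)$ is $e^x\big(G'(e^x)+e^xG''(e^x)\big)$, which is positive when $e^x$ is small. Choose $\alpha_*\in(0,\frac1{10}]$ so that $f$ is strictly increasing on $(0,\alpha_*]$, $g=G\circ f$ there, and $x\mapsto G(e^x)$ is strictly convex for $x\le\log f(\alpha_*)$.

For $\alpha,\beta\in(0,\alpha_*]$, let $x=\log f(\alpha)$ and $y=\log f(\beta)$. The numbers $A,B$ determine $x+y$ and $G(e^x)+G(e^y)$. When $x+y$ is fixed, the second quantity is a strictly increasing function of $|x-y|$, by strict convexity. So $A$ and $B$ determine $\{x,y\}$, and hence $\{\alpha,\beta\}$.
\end{proof}

This completes the proof of Theorem~B, and with it the proof of the Main Theorem.

\end{document}
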